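# The Edwards Polymer Measure on Rough Metric Measure Spaces in the Full Subcritical Regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** On compact metric measure spaces with sub-Gaussian heat kernel bounds, we construct Edwards' measure of self-repelling diffusion paths whenever the spectral dimension satisfies $d_s<4$. The coupling constant and the length of the polymer are arbitrary. After renormalization by one deterministic potential, the regularized measures converge, and temporal and spatial cutoffs give the same limit. In the limit, consecutive parts of the path repel each other through their intersection local time. This carries the theorems of Varadhan and Westwater for Brownian motion in dimensions two and three to manifolds, to fractals, and to the range $3<d_s<4$, where the number of divergent orders is unbounded. The analytic input is a Caccioppoli-type estimate for energies smoothed by the heat semigroup, following Chen and Yang.

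## 1 Introduction

Let $X$ be a symmetric diffusion with law $\mathbb P_x$. For $\lambda>0$, our aim is to give a meaning to the polymer measure

$$\frac1Z\exp\Big(-\lambda\iint_{0<r<s<t}\delta(X_r,X_s)\,dr\,ds\Big)\,\mathbb P_x(dX).\tag{1.1}$$

Edwards [Ed65] proposed (1.1) as a model of a polymer with excluded volume. It is the continuum counterpart of the self-avoiding walk, and Symanzik's representation ties it to $\Phi^4$ field theory.

The double integral is infinite once the spectral dimension $d_s$ is at least $2$. By power counting, the term of order $\lambda^n$ diverges when $n(2-d_s/2)\le1$. One therefore expects (1.1) to exist, after renormalization, for every $d_s<4$.

Varadhan [Va69] treated planar Brownian motion by subtracting the mean of the exponent. For other processes, this method was developed by Rosen [Ro88] and by Grothaus, Oliveira, da Silva and Streit [GOSS11]. Centering is not enough at $d_s=3$, where the second order diverges. Brownian motion in $\mathbb R^3$ was treated by Westwater [We80, We82], and Bolthausen [Bo93] gave a shorter construction at small coupling. Dynamics for that measure were built in [AKLN23]. To our knowledge, no construction was known for any $d_s\in(3,4)$, or for $d_s=3$ outside the flat setting.

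The weight in (1.1) is formally the average of an Anderson semigroup with imaginary white noise. Pathwise constructions of Anderson operators now reach the full subcritical regime, see [MvZ22, FMM26]. They do not supply the integrability needed to take this average.

We settle the existence problem for all $d_s<4$, on the spaces where Chen and Yang [CY26] solved Wick renormalized stochastic quantization equations. Such spaces have no Fourier transform, no Taylor expansion and in general no pointwise gradient. The key observation of [CY26, Lemma 4.4 and Theorem 4.5] is that the energy of a function only has to be estimated after smoothing by the heat semigroup, and that a Caccioppoli inequality does this.

We apply that idea to the two-point function $g_t$ of the polymer. Gluing two polymers of length $s$ gives $g_{2s}=g_sg_s-R_s$, with $R_s$ symmetric, non-negative and small. This error recurs $t/2s$ times in a polymer of length $t$, so its size alone is of no use. We split it into a potential, which the counterterm absorbs, and an energy form. The smoothed energy estimate shows that all the copies of the energy form together cost only a logarithmic factor. No order of perturbation theory has to be computed.

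Several other ingredients are borrowed. The dyadic decomposition in time goes back to Westwater. Bounding $R_s$ by one diagram is the first of the skeleton inequalities of [BFF84], and related inequalities drive the infrared analysis of [DMPS26]. Subtracting the linear solution is the device of [DPD03]. Tuning a counterterm scale by scale is standard in renormalization group arguments, see [Ku16]. Section 5 uses Lindeberg's replacement method.

### 1.1 Assumptions and Main Results

Let $(M,d)$ be a compact metric space with a finite Borel measure $\mu$ of full support. We write $dx$ for $\mu(dx)$. Let $P_t=e^{-tL}$ be a symmetric Markov semigroup on $L^2(\mu)$ with Dirichlet form $\mathcal E$, and let $X$ be the associated diffusion.

**Assumption 1.1.** The semigroup has a jointly continuous kernel with $\int p_t(x,y)\,dy=1$. There are $d_h>0$ and $d_w\ge2$ such that $\mu(B(x,r))\asymp r^{d_h}$ for $r\le\operatorname{diam}M$ and, for $t\le1$,

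$$t^{-d_h/d_w}\,\Phi\Big(C_1\frac{d(x,y)}{t^{1/d_w}}\Big)\lesssim p_t(x,y)\lesssim t^{-d_h/d_w}\,\Phi\Big(C_2\frac{d(x,y)}{t^{1/d_w}}\Big),\qquad\Phi(u)=e^{-u^{d_w/(d_w-1)}}.\tag{HK}$$

The spectral dimension is $d_s=2d_h/d_w$. We assume $d_s<4$ throughout, and set

$$\nu=d_s/2,\qquad\kappa=\min\{2-\nu,\tfrac12\},\qquad\ell_t=t^{1/d_w},\qquad\beta=d_w+1.$$

A *cutoff* is a pair $\rho=(\varepsilon,\delta)\in[0,1]\times(0,1]$. For a cutoff and a bounded Borel function $c$ on $M$, define

$$J^\rho_t=\iint_{0<r<s<t}\mathbf 1_{\{s-r>\varepsilon\}}\,p_\delta(X_r,X_s)\,dr\,ds,$$

$$W^{\rho,c}_t(x;dX)=\exp\Big(-\lambda J^\rho_t+\int_0^tc(X_s)\,ds\Big)\,\mathbb P_x(dX).\tag{1.2}$$

For a partition $\mathbf t=(0=t_0<\dots<t_k=t)$ and points $\mathbf z=(z_0,\dots,z_k)$, let $w(\mathbf t,\mathbf z)$ denote the density of $(X_{t_1},\dots,X_{t_k})$ under such a measure started at $z_0$. We compare these densities with

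$$q_t(x,y)=\frac{\ell_t^{\beta}}{(\ell_t+d(x,y))^{d_h+\beta}},\qquad Q(\mathbf t,\mathbf z)=\prod_{i=1}^kq_{t_i-t_{i-1}}(z_{i-1},z_i).$$

We write $W_s*W_t$ for the concatenation of two path measures, the second started at the endpoint of the first.

**Theorem 1.2.** *Suppose Assumption 1.1 holds with $d_s<4$, and let $\lambda>0$. There are deterministic bounded functions $c_\rho$ and a number $\tau>0$ with the following properties.*

1. *For all $t>0$ and $x\in M$, the measures $W_t^{\rho,c_\rho}(x;\cdot)$ converge weakly on $C([0,t],M)$, as $\rho\to(0,0)$, to a finite non-zero measure $W_t(x;\cdot)$. In particular the normalized measures converge. The finite-dimensional densities converge uniformly in $\mathbf z$.*

2. *For $t\le\tau$, the densities of $W_t$ satisfy*
$$\Big|w(\mathbf t,\mathbf z)-\prod_{i=1}^kp_{t_i-t_{i-1}}(z_{i-1},z_i)\Big|\le C_k\,t^\kappa\,Q(\mathbf t,\mathbf z).$$

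3. *For all $s,t>0$ and $x\in M$, the functionals $I^\delta=\int_0^s\int_s^{s+t}p_\delta(X_r,X_u)\,du\,dr$ converge in $L^2(W_s*W_t(x;\cdot))$ to a limit $I$ as $\delta\downarrow0$, and*
$$W_{s+t}(x;\cdot)=e^{-\lambda I}\,(W_s*W_t)(x;\cdot).\tag{1.3}$$
*If $s=t$ is small, then $(W_t*W_t)(x;\cdot)[I]\gtrsim t^{2-\nu}$. In particular the interaction survives in the limit.*

**Corollary 1.3.** *If a group of isometries preserving $\mu$ and $p_t$ acts transitively on $M$, then $c_\rho$ is constant. Hence $Z_\rho^{-1}e^{-\lambda J_t^\rho}\,\mathbb P_x$ converges weakly, with no counterterm.*

**Remark 1.4.** Like the Wick counterterm of [CY26], $c_\rho$ depends on the position in general. We obtain it as the unique solution of a normalization condition (Proposition 4.4), and we give no closed formula for it.

### 1.2 Interpretations and examples

*The hypotheses.* Assumption 1.1 is the setting of [CY26] without the restriction $d_h\ge d_w$. The Hölder exponent $\Theta$ of the heat kernel, which limits the results there, plays no role here. Our energy estimate uses a supremum norm in place of an oscillation, at the price of a logarithm that we can afford.

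*Dimension three.* The theorem covers Brownian motion on every closed three-manifold. It also covers symmetric uniformly elliptic diffusions in divergence form on $\mathbb T^3$ with measurable coefficients.

*Dimensions between three and four.* Let $V$ be the Vicsek fractal and $M=V\times V\times V$. Then $d_s=6\log5/\log15\approx3.57$, and the first four orders diverge by power counting. Every value in $(3,4)$ occurs, since all pairs with $2\le d_w\le d_h+1$ are realized by compact spaces, see [CY26, Section 1.2].

*Open questions.* We expect $W_t$ to be singular with respect to $\mathbb P_x$ when $d_s\ge3$, as it is in $\mathbb R^3$, but we do not prove this. We do not treat $d_s\ge4$ or the behavior of long polymers.

### 1.3 Paper Organization

Section 2 collects kernel estimates and bounds the moments of intersection functionals. Section 3 contains the energy estimate and a discrete Schauder estimate. In Section 4 we construct the counterterm and prove uniform bounds. Section 5 removes the cutoffs, and Section 6 proves the main results. Two elementary proofs are deferred to the Appendix.

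## 2 Preliminaries

Implicit constants may depend on the space, on $\lambda$, on a time horizon $T\ge1$ and on integer parameters such as $k$ and $n$. They do not depend on the cutoff unless we say so. A *dyadic* number is one of the form $2^{-j}$ with $j\ge0$.

Kernels are identified with operators, so juxtaposition means composition. Functions act by multiplication. We write $\|b\|$ for the supremum norm of a function, and
$$\|A\|_t=\sup_{x,y}\frac{|A(x,y)|}{q_t(x,y)}$$
for a kernel.

### 2.1 Heat kernel estimates

By (HK), and because $p_t\ge\min p_1>0$ for $t\ge1$,

$$p_t(x,y)\gtrsim t^{-\nu}\qquad\text{whenever }t>0\text{ and }d(x,y)\le\ell_t.\tag{2.1}$$

The upper bound in (HK) also holds for $t|\partial_tp_t|$, see [Da97] and [CY26, Proposition 2.3]. We use only the consequences

$$\|LP_t\|_{L^\infty\to L^\infty}\lesssim t^{-1}\quad(t>0),\qquad\sup_{x,y}|\partial_tp_t(x,y)|\lesssim t^{-1-\nu}\quad(t\le2).\tag{2.2}$$

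**Lemma 2.1.** *We have $q_t\le t^{-\nu}$, and $p_t\lesssim q_t$ for $t\le T$. For $0\le a<\beta$ we have $\int q_t(x,y)\,d(x,y)^a\,dy\lesssim\ell_t^a$. Moreover,*

$$q_s(x,z)\,q_t(z,y)\lesssim q_{s+t}(x,y)\,\big(q_s(x,z)+q_t(z,y)\big),\tag{2.3}$$

$$q_s(x,y)\lesssim\sum_{i\ge0}2^{-i\beta}\,p_{2^{id_w}s}(x,y).\tag{2.4}$$

The proof is in the Appendix. It follows that $\|AB\|_{s+t}\lesssim\|A\|_s\|B\|_t$ and $\|A1\|\lesssim\|A\|_t$.

### 2.2 Path kernels and intersection functionals

A *path kernel* of length $u$ is a measurable family $\Xi(x,y)$ of finite signed measures on continuous paths from $x$ to $y$, indexed by $[0,u]$. We require that the positions at the interior times of every partition $\mathbf t$ have a density $\xi(\mathbf t,\mathbf z)$, with $z_0=x$ and $z_k=y$. Let $[\Xi]_k$ be the supremum of $|\xi|/Q$ over all $\mathbf z$ and all partitions with at most $k$ steps.

The *free* kernel $\mathsf P_t(x,y)$ is $p_t(x,y)$ times the law of the bridge of $X$, see [FPY93]. A *model* is a pair $(\rho,c)$. Its kernel $\mathsf W_t(x,y)$ is $\mathsf P_t(x,y)$ multiplied by the weight in (1.2). The total mass of $\mathsf W_t(x,y)$ is the two-point function $g_t(x,y)$, which is symmetric by time reversal.

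An *interaction* between two paths $\omega,\omega'$ is a functional
$$I=\iint_Ap_\delta(\omega_r,\omega'_s)\,dr\,ds,$$
where $A$ is a Borel set. It has *width* $h$ if one of the two time variables is confined to an interval of length $h$.

Cutting a path at the times of $\mathbf t$ gives

$$w(\mathbf t,\mathbf z)=\Big(\bigotimes_{i=1}^k\mathsf W_{t_i-t_{i-1}}(z_{i-1},z_i)\Big)\big[e^{-\lambda I}\big],\tag{2.5}$$

where $I$ is a sum of interactions between distinct pieces. Since $I\ge0$,

$$g_{s+u}\le g_sg_u,\qquad[\mathsf W_t]_k\le\Big(1\vee\sup_{u\le t}\|g_u\|_u\Big)^k.\tag{2.6}$$

We also record that, for paths of length $t$,

$$\text{replacing }c\text{ by }c+b\text{ multiplies each weight by a factor in }\big[e^{-t\|b\|},e^{t\|b\|}\big].\tag{2.7}$$

**Lemma 2.2.** *Let $\Xi_1,\dots,\Xi_m$ be path kernels of lengths $u_i\le T$, with $\Xi_2,\dots,\Xi_m$ non-negative. Let $G$ be a $[0,1]$-valued function of the paths $\omega^2,\dots,\omega^m$. Let $I_1,\dots,I_n$ be interactions of widths $h_a\le T$, each between two distinct paths. Then, uniformly in the parameters $\delta$ of the interactions,*

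$$\Big|\Big(\bigotimes_i\Xi_i(x_i,y_i)\Big)\Big[G\prod_aI_a\Big]\Big|\lesssim\prod_ah_a^\kappa\ \prod_i[\Xi_i]_{n+1}\,q_{u_i}(x_i,y_i).$$

*Proof.* Write $\prod_aI_a$ as an integral over $2n$ marked times. Fix these times and the paths $\omega^2,\dots,\omega^m$. The integral over $\omega^1$ involves at most $n$ of its positions, so we may bound their density in absolute value by $[\Xi_1]_{n+1}Q$. What remains is non-negative. We drop $G$ and bound the other densities in the same way. This leaves an integral of kernels $q$ along the paths and one kernel $p_\delta$ for each interaction.

We remove the interactions one at a time. Take one, with times $r,s$ and positions $z,z'$. Let $r^*$ be the distance from $r$ to the nearest endpoint or other remaining marked time on its path, and define $s^*$ likewise.

By (2.3), the two kernels $q$ containing $z$ are bounded by the kernel $q$ joining the two neighbors of $z$, times a function $f(z)$ with $\|f\|_{L^1}\lesssim1$ and $\|f\|\lesssim(r^*)^{-\nu}$. The point $z'$ lies on another path and gives a function $f'$ in the same way. Since $P_\delta$ contracts $L^1$ and $L^\infty$,

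$$\iint f(z)\,p_\delta(z,z')\,f'(z')\,dz\,dz'\lesssim\max(r^*,s^*)^{-\nu}.\tag{2.8}$$

Integrating over $r$ and $s$ gives at most a constant times
$$\int_0^{h}\!\!\int_0^T\max(r,s)^{-\nu}\,ds\,dr\lesssim\int_0^hr^{\kappa-1}\,dr\lesssim h^\kappa,$$
where $h$ is the width. The remaining integral has the same form with one interaction fewer. ∎

**Lemma 2.3.** *Let $I^\delta$ and $I^{\delta'}$ be interactions over the same set $A$. As $\delta,\delta'\downarrow0$,*

$$\big(\mathsf P_u(x,y)\otimes\mathsf P_{u'}(x',y')\big)\big[(I^\delta-I^{\delta'})^2\big]=o(1)\,q_u(x,y)\,q_{u'}(x',y'),$$

*uniformly in $A$, in $u,u'\le T$ and in the endpoints.*

The proof is in the Appendix.

## 3 Energy and Schauder estimates

### 3.1 Smoothed energy

For a function $\psi$, define its energy density at scale $s$ by
$$\Gamma_s(\psi)(u)=\int q_s(u,v)\,(\psi(u)-\psi(v))^2\,dv.$$
The next lemma is our version of the Caccioppoli estimate of [CY26]. The heat kernel itself serves as the cutoff function.

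**Lemma 3.1.** *Let $\psi=p_t(\cdot,y)$ for some $t>0$ and $y\in M$. For all $s,r>0$ and $x\in M$,*

$$\int_M\Gamma_s(\psi)\lesssim s\,\mathcal E(\psi,\psi),\qquad\int_{B(x,r)}\Gamma_s(\psi)\lesssim s\,r^{d_h}\big(r^{-d_w}\|\psi\|^2+\|\psi\|\,\|L\psi\|\big).$$

*Proof.* By (2.4) and $\sum_i2^{-i\beta}2^{id_w}<\infty$, it suffices to prove both bounds for
$$\gamma_s(u)=\int p_s(u,v)\,(\psi(u)-\psi(v))^2\,dv.$$
Expanding the square gives

$$\gamma_s=(P_s-1)(\psi^2)+2\psi\,(1-P_s)\psi.\tag{3.1}$$

Hence $\int\gamma_s=2\langle\psi,(1-P_s)\psi\rangle\le2s\,\mathcal E(\psi,\psi)$.

Now apply $P_a$ to (3.1), with $a=r^{d_w}$. By (2.2),
$$\|P_a\gamma_s\|\lesssim\frac sa\,\|\psi\|^2+s\,\|\psi\|\,\|L\psi\|.$$
By (2.1) we have $\mathbf 1_{B(x,r)}\lesssim r^{d_h}p_a(x,\cdot)$, and the second bound follows. ∎

### 3.2 Discrete Schauder estimate

For a kernel $A$, a bounded function $b$ and $t/h\in\mathbb N$, set

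$$\mathcal S_{h,t}A=\sum_{j=0}^{t/h-1}P_{jh}\,A\,P_{t-(j+1)h},\qquad\mathcal V_tb=\int_0^tP_u\,b\,P_{t-u}\,du.$$

Clearly $|\mathcal V_tb|\le t\|b\|\,p_t$. The trivial bound on $\mathcal S_{h,t}A$ loses a factor $t/h$. For symmetric $A$, nearly all of this loss comes from the potential $A1$.

**Proposition 3.2.** *Let $s<t\le1$ be dyadic and let $E$ be a symmetric kernel. Then*

$$\Big\|\mathcal S_{2s,t}E-\frac1{2s}\mathcal V_t(E1)\Big\|_t\lesssim(t/s)^{\kappa/4}\,\|E\|_s.$$

*Proof.* Assume $\|E\|_s=1$. Put $e=E1$, $h=2s$ and $n=t/h$. The kernel to be estimated is $\sum_{j=0}^{n-1}T_j$, where

$$T_j=P_{t_1}EP_{t_2}-\frac1h\int_{t_1}^{t_1+h}P_u\,e\,P_{t-u}\,du,\qquad t_1=jh,\quad t_2=t-(j+1)h.$$

Each $T_j$ satisfies $\|T_j\|_t\lesssim1$, which takes care of $j=0$ and $j=n-1$. Transposition exchanges $j$ and $n-1-j$. We may thus assume $h\le t_1\le t_2$, so that $t_2\asymp t$.

Let $R=C\log(t/s)\ge1$. We take $C$ so large that each factor $e^{-cR}$ below is at most $s/t$. We claim that

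$$|T_j(x,y)|\lesssim R^{d_h/2}\,j^{-1}\,t^{-\nu}\qquad\text{for all }x,y,\tag{3.2}$$

$$|T_j(x,y)|\lesssim(s/t)\,q_t(x,y)\qquad\text{if }d(x,y)\ge R\ell_t.\tag{3.3}$$

When $d(x,y)\le R\ell_t$ we have $t^{-\nu}\lesssim R^{d_h+\beta}q_t(x,y)$. Summing over $j$ therefore bounds the norm by a power of $R$, which proves the proposition.

*Proof of (3.2).* By (2.2), the kernel of $P_{t_1}eP_{t_2}-P_ueP_{t-u}$ is $O(j^{-1}t^{-\nu})$ for $u\in[t_1,t_1+h]$. It remains to bound $P_{t_1}(E-e)P_{t_2}$. Put $\varphi=p_{t_1}(x,\cdot)$ and $\psi=p_{t_2}(\cdot,y)$. The symmetry of $E$ gives

$$P_{t_1}(E-e)P_{t_2}(x,y)=-\frac12\iint E(u,v)\,(\varphi(u)-\varphi(v))\,(\psi(u)-\psi(v))\,du\,dv.$$

By (HK) and (2.2),
$$\mathcal E(\varphi,\varphi)\lesssim t_1^{-1-\nu},\qquad\|\psi\|\lesssim t^{-\nu},\qquad\|L\psi\|\lesssim t^{-1-\nu}.$$

Let $B=B(x,R\ell_{t_1})$. By Cauchy–Schwarz and Lemma 3.1, the pairs with $u\in B$ or $v\in B$ contribute at most a constant times

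$$\Big(\int_M\Gamma_s(\varphi)\int_B\Gamma_s(\psi)\Big)^{1/2}\lesssim\big(s\,t_1^{-1-\nu}\big)^{1/2}\big(s\,R^{d_h}t_1^{\nu-1}t^{-2\nu}\big)^{1/2}=R^{d_h/2}\,\frac s{t_1}\,t^{-\nu}.$$

The other pairs contribute $O\big(\|\psi\|\int_{B^c}\varphi\big)=O(e^{-cR}t^{-\nu})$. This proves (3.2).

*Proof of (3.3).* Write $r=d(x,y)$, so that $q_t(x,y)\asymp\ell_t^\beta r^{-d_h-\beta}$. In $P_{t_1}EP_{t_2}(x,y)$, one of the three steps has length at least $r/3$. We bound that step pointwise and integrate the other two.

If the long step is a heat kernel $p_u$ with $u\le t$, its value is at most a constant times $\ell_u^{-d_h}e^{-c'r/\ell_u}\lesssim e^{-cR}q_t(x,y)$. If it is $E$, its value is at most a constant times $\ell_s^\beta r^{-d_h-\beta}\lesssim(s/t)\,q_t(x,y)$. Finally,
$$|P_ueP_{t-u}(x,y)|\lesssim p_t(x,y)\lesssim e^{-cR}q_t(x,y).\qquad∎$$

## 4 Renormalization of the two-point function

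### 4.1 The remainder equation

Fix a model. Let $D_t=g_t-p_t$, and define

$$E_{s,u}:=D_{s+u}-P_sD_u-D_sP_u=D_sD_u-R_{s,u},\tag{4.1}$$

where, by (2.5),

$$R_{s,u}(x,y):=(g_sg_u-g_{s+u})(x,y)=\int\big(\mathsf W_s(x,z)\otimes\mathsf W_u(z,y)\big)\big[1-e^{-\lambda I}\big]\,dz.\tag{4.2}$$

The kernel $E_s:=E_{s,s}$ is symmetric. Put $e_s=E_s1$.

Expanding the exponential in (1.2) gives $|D_t-\mathcal V_tc|\le C_{\delta,c}\,t^2p_t$ for $t\le1$. Thus $\|D_t\|_t=O(t)$ and $\|E_s\|_s=O(s^2)$, with constants that depend on the model. We may therefore define the *running potential* at a dyadic scale $t$ by

$$m_t=c+\sum_{s<t}\frac{e_s}{2s}.\tag{4.3}$$

Here and below, sums over $s$ run over dyadic numbers. Primes refer to a second model.

**Proposition 4.1.** *Consider two models, the second of which may be the free one with $\lambda=0$ and $c=0$. Let $\sigma\le\frac12$ be dyadic and $\gamma\in\{\kappa/2,\kappa\}$. Suppose that*
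$$\|E_{s,u}-E'_{s,u}\|_s\le Zs^\gamma\qquad\text{for all dyadic }s\le\sigma\text{ and all }u\le s.$$
*Then, for dyadic $s\le2\sigma$ and all $t\le2\sigma$,*

$$\|m_s-m_s'\|\le\|m_\sigma-m'_\sigma\|+CZs^{\gamma-1},\qquad\|D_t-D_t'\|_t\le C\big(Zt^\gamma+t\,\|m_\sigma-m'_\sigma\|\big).$$

*Proof.* The first bound follows from (4.3), since $\gamma<1$.

Let $t$ be dyadic. By (4.1), for dyadic $s<t$,
$$\mathcal S_{2s,t}D_{2s}=\mathcal S_{s,t}D_s+\mathcal S_{2s,t}E_s.$$
We have $\mathcal S_{t,t}D_t=D_t$. Also $\mathcal S_{s,t}\mathcal V_sc=\mathcal V_tc$, so that $\mathcal S_{s,t}D_s\to\mathcal V_tc$ as $s\to0$. Summing over $s$ gives

$$D_t=\mathcal V_tm_t+\sum_{s<t}\Big(\mathcal S_{2s,t}E_s-\frac1{2s}\mathcal V_te_s\Big).\tag{4.4}$$

Subtract the same identity for the second model and apply Proposition 3.2. Since $\sum_{s<t}(t/s)^{\kappa/4}s^\gamma\lesssim t^\gamma$, this proves the second bound for dyadic $t$.

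For other $t$, take the binary expansion $t=s_1+s_2+\cdots$, and put $u_i=t-s_1-\dots-s_i<s_i$. Iterating (4.1), with the convention $E_{s,0}=0$, gives
$$D_t=\sum_iP_{s_1+\dots+s_{i-1}}\big(D_{s_i}P_{u_i}+E_{s_i,u_i}\big).$$
The remainder in this iteration vanishes because $\|D_u\|_u=O(u)$. Hence
$$\|D_t-D'_t\|_t\lesssim\sum_i\big(\|D_{s_i}-D'_{s_i}\|_{s_i}+Zs_i^\gamma\big),$$
and the dyadic case finishes the proof. ∎

### 4.2 A priori bounds and the counterterm

Let $K\ge1$ and let $\sigma\le\frac12$ be dyadic. We call a model *$(K,\sigma)$-regular* if

$$\|D_t\|_t\le Kt^\kappa\quad\text{for all }t\le\sigma,\qquad\text{and}\qquad\|m_\sigma\|\le K\sigma^{\kappa-1}.$$

**Lemma 4.2.** *There is a constant $K_0\ge1$ with the following property. Suppose that $\|D_t\|_t\le Kt^\kappa$ for $t\le\sigma$, and that $K^2\sigma^\kappa\le1$. Then*

$$\|R_{s,u}\|_s\le K_0s^\kappa\qquad(u\le s\le\sigma),\tag{4.5}$$

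*and, for dyadic $s\le2\sigma$ and all $t\le2\sigma$,*
$$\|m_s\|\le\|m_\sigma\|+K_0s^{\kappa-1},\qquad\|D_t\|_t\le K_0\big(t^\kappa+t\,\|m_\sigma\|\big).$$

*Proof.* We have $g_u\lesssim q_u$ for $u\le\sigma$, with a constant independent of $K$. Now (4.5) follows from (4.2), the inequality $1-e^{-\lambda I}\le\lambda I$, (2.6) and Lemma 2.2.

Also $\|D_sD_u\|_s\lesssim K^2s^{2\kappa}\le s^\kappa$. Hence $\|E_{s,u}\|_s\lesssim s^\kappa$, again independently of $K$. Apply Proposition 4.1 with $\gamma=\kappa$ and the free model. ∎

**Lemma 4.3.** *There is a constant $C_*\ge1$, and for each $K\ge K_0$ a number $\tau_K>0$, with the following properties. Let $(\rho,c)$ be $(K,\sigma)$-regular, with $\sigma\le\tau_K$.*

1. *For every bounded Borel function $m$ with $\|m\|\le K\sigma^{\kappa-1}$, there is a $(C_*K,\sigma)$-regular model $(\rho,c')$ with $m'_\sigma=m$.*
2. *If $(\rho,c')$ is also $(K,\sigma)$-regular, then $\|c-c'\|\le2\|m_\sigma-m_\sigma'\|$.*

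*Proof.* Consider two potentials $c,c'$ with the same cutoff and with $\sigma\|c-c'\|\le1$. Suppose that both models satisfy $\|D_t\|_t\le K't^\kappa$ for $t\le\sigma$, where $K'^2\sigma^\kappa\le1$. By (2.7) and (4.2), for $s<\sigma$,

$$\|D_s-D_s'\|_s\lesssim s\,\|c-c'\|,\qquad|R_{s,s}-R'_{s,s}|\lesssim s\,\|c-c'\|\,R_{s,s}.$$

With (4.5), this gives $\|e_s-e'_s\|\lesssim K's^{1+\kappa}\|c-c'\|$. Therefore, if $\sigma$ is small in terms of $K'$,

$$\|(m_\sigma-c)-(m'_\sigma-c')\|\le CK'\sigma^\kappa\,\|c-c'\|\le\tfrac12\|c-c'\|.\tag{4.6}$$

For part 1, consider the ball $\|c'-c\|\le4K\sigma^{\kappa-1}$ in the space of bounded Borel functions. On this ball $t\|c'-c\|\le4Kt^\kappa$ for $t\le\sigma$. So (2.7) gives $\|D'_t\|_t\le C_*Kt^\kappa$, with $C_*$ independent of $K$. By (4.6), the map $c'\mapsto c'-m'_\sigma+m$ is a $\frac12$-contraction on the ball. It moves the center by at most $2K\sigma^{\kappa-1}$, so it preserves the ball. Its fixed point is the required potential.

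For part 2, let $\sigma'\le\sigma$ be the largest dyadic number with $\sigma'\|c-c'\|\le1$. By (4.6) at scale $\sigma'$ and Lemma 4.2,
$$\|c-c'\|\le2\|m_{\sigma'}-m'_{\sigma'}\|\le8K\sigma'^{\,\kappa-1}.$$
If $\sigma'<\sigma$, then $\frac12<\sigma'\|c-c'\|\le8K\sigma^\kappa$, which is false for small $\tau_K$. So $\sigma'=\sigma$, and the claim follows. ∎

Put $K_1=C_*K_0$ and $K_2=K_1+1$. Fix a dyadic $\tau\le\min(\tau_{K_0},\tau_{K_2},\frac12)$ with $K_2^2\tau^\kappa\le1$. We take it so small that $\|D_t\|_t\le K_0\tau^\kappa$ implies $g_t1\ge\frac12$.

**Proposition 4.4.** *For each cutoff $\rho$ there is a unique $c_\rho$ such that $(\rho,c_\rho)$ is $(K_0,\tau)$-regular and $m_\tau=0$. This model is $(K_0,\sigma)$-regular for every dyadic $\sigma\le\tau$, and*

$$\sup_\rho\ \sup_{t\le T}\ [\mathsf W_t^{\rho,c_\rho}]_k<\infty,\tag{4.7}$$

$$\sup_\delta\|c_{(\varepsilon,\delta)}\|<\infty\qquad\text{for each }\varepsilon>0.\tag{4.8}$$

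*Proof.* For $c=0$ we have $\|D_t\|_t=O_\delta(t^2)$ and $\|m_\sigma\|=O_\delta(\sigma)$. So $(\rho,0)$ is $(K_0,\sigma)$-regular for some small $\sigma$.

Suppose that some model with cutoff $\rho$ is $(K_0,\sigma)$-regular, with $\sigma\le\tau$. Lemma 4.3(1) gives a $(K_1,\sigma)$-regular model with $m_\sigma=0$. By Lemma 4.2, the new model is $(K_0,\sigma')$-regular for all dyadic $\sigma'\le\min(2\sigma,\tau)$. Repeating this step until $\sigma=\tau$ proves existence. Uniqueness follows from Lemma 4.3(2).

For (4.7), cut $[0,t]$ into a bounded number of pieces of length at most $\tau$ and use (2.6).

For (4.8), let $\sigma$ be the largest dyadic number not exceeding $\min(\varepsilon,\tau)$. Up to time $\sigma$, the model $(\rho,0)$ is the free one, so its running potential at scale $\sigma$ vanishes. Lemma 4.3(2) gives $\|c_\rho\|\le2K_0\sigma^{\kappa-1}$. ∎

From now on we write $\mathsf W^\rho$ for $\mathsf W^{\rho,c_\rho}$.

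## 5 Removal of the cutoffs

### 5.1 The temporal cutoff

**Proposition 5.1.** *For small $\varepsilon>0$, uniformly in $\delta\in(0,1]$ and $t\le T$,*
$$\big[\mathsf W_t^{(\varepsilon,\delta)}-\mathsf W_t^{(0,\delta)}\big]_k\lesssim\varepsilon^{\kappa/5}.$$

Let $\sigma$ be the smallest dyadic number with $\sigma\ge\varepsilon^{\kappa/4}$. Unprimed symbols refer to the model $((\varepsilon,\delta),c_{(\varepsilon,\delta)})$. Applying Lemma 4.3(1) to $c_{(0,\delta)}$, we choose a $(K_1,\sigma)$-regular model $((0,\delta),c')$ with
$$m'_\sigma=m_\sigma.$$
Primed symbols refer to this model. We first compare the two models on short intervals, and then on long ones.

**Lemma 5.2.** *For small $\varepsilon$ and $t\le\sigma$, we have $[\mathsf W_t-\mathsf W'_t]_k\lesssim\sigma^2$.*

*Proof.* Put $y_k=\sup_{t\le\sigma}[\mathsf W_t-\mathsf W'_t]_k$. Thus $y_1=\sup_{t\le\sigma}\|D_t-D'_t\|_t$. We first show, by induction on $n$, that for all $k$

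$$y_k\le C_{k,n}\big(y_1+\sigma^{n\kappa}+\varepsilon^\kappa\big).\tag{5.1}$$

The case $n=0$ follows from (2.6). For the inductive step, write $w$ and $w'$ as in (2.5), with interactions $I$ and $I'$. The difference $I'-I$ involves only times within $\varepsilon$ of the end of a piece, so it is a sum of interactions of width $\varepsilon$. By Lemma 2.2, replacing $I'$ by $I$ in $w'$ costs $O(\varepsilon^\kappa Q)$.

Next use
$$\Big|e^{-\lambda I}-\sum_{j=0}^n\frac{(-\lambda I)^j}{j!}\Big|\le(\lambda I)^{n+1}.$$
By Lemma 2.2, the remainder contributes $O(\sigma^{(n+1)\kappa}Q)$ to each of $w$ and $w'$. In the term of order $j$, replace $\mathsf W$ by $\mathsf W'$ one piece at a time. The same lemma bounds the difference by $O(\sigma^{j\kappa}y_{j+1}Q)$. Thus
$$y_k\lesssim y_1+\sigma^\kappa y_{n+1}+\sigma^{(n+1)\kappa}+\varepsilon^\kappa,$$
and the induction hypothesis gives (5.1) for $n+1$.

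Fix $n\ge2/\kappa$. Then (5.1) reads $y_k\lesssim y_1+\sigma^2$.

Now apply the same expansion to (4.2), where the term of order zero is absent. For $u\le s\le\sigma$ we obtain
$$\|R_{s,u}-R'_{s,u}\|_s\lesssim s^\kappa y_{n+1}+s^{(n+1)\kappa}+\min(\varepsilon,s)^\kappa\lesssim s^{\kappa/2}(y_1+\sigma^2).$$
Here we used $\min(\varepsilon,s)^\kappa\le\varepsilon^{\kappa/2}s^{\kappa/2}\le\sigma^2s^{\kappa/2}$. Regularity also gives $\|D_sD_u-D'_sD'_u\|_s\lesssim s^\kappa y_1$.

Since $m_\sigma=m'_\sigma$, Proposition 4.1 with $\gamma=\kappa/2$ yields
$$y_1\lesssim\sigma^{\kappa/2}(y_1+\sigma^2).$$
For small $\sigma$ it follows that $y_1\lesssim\sigma^2$, and hence $y_k\lesssim\sigma^2$. ∎

**Lemma 5.3.** *For small $\varepsilon$ and $t\le T$, we have $[\mathsf W_t-\mathsf W'_t]_k\lesssim\sigma^2+t\sigma$.*

*Proof.* Let $B=\sup_{\rho}\sup_{u\le T}[\mathsf W^\rho_u]_1$, which is finite by (4.7). We argue first under the provisional hypothesis
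$$\|g'_u\|_u\le B+1\qquad\text{for }u\le T.\tag{5.2}$$

Fix a partition $\mathbf t$ of $[0,t]$ with at most $k$ steps. Refine it by adding the multiples of $\sigma$. This gives $0=s_0<\dots<s_N=t$, with $N\le k+t/\sigma$.

Define a hybrid path kernel $\mathsf H_j$ as follows. Its potential is $c$ before time $s_j$ and $c'$ afterwards. A pair of times $r<s$ interacts when $s-r>\varepsilon$ or $r\ge s_j$. Then $\mathsf H_0=\mathsf W'_t$ and $\mathsf H_N=\mathsf W_t$. It suffices to show that the densities of $\mathsf H_j$ and $\mathsf H_{j-1}$ at $\mathbf t$ differ by $O(\sigma^2Q)$.

Cut the path at the times of $\mathbf t$ and at $s_{j-1}$ and $s_j$. Call $[s_{j-1},s_j]$ the middle piece. The two hybrids compare as follows.

- In both, the earlier pieces carry $\mathsf W$ and the later ones carry $\mathsf W'$. The interactions among these pieces give a common factor $G\in[0,1]$.
- The middle piece carries $\mathsf W$ in $\mathsf H_j$ and $\mathsf W'$ in $\mathsf H_{j-1}$.
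- Let $I$ be the total interaction of the middle piece with the others in $\mathsf H_j$. It is a sum of interactions of width $\sigma$. In $\mathsf H_{j-1}$ there are additional interactions of width $\varepsilon$.

By Lemma 2.2, deleting the additional interactions costs $O(\varepsilon^\kappa)=O(\sigma^2)$. Now expand $e^{-\lambda I}$ to an order $n\ge2/\kappa$. The remainder costs $O(\sigma^{(n+1)\kappa})$. To each of the other terms apply Lemma 2.2, with $\Xi_1=\mathsf W-\mathsf W'$ on the middle piece. By Lemma 5.2, each costs $O(\sigma^2)$.

All these costs multiply the product of the kernels $q$ over the pieces. Integrating over the at most two added positions turns this product into $O(Q(\mathbf t,\mathbf z))$. This proves the lemma under (5.2).

It remains to verify (5.2). For $u\le\sigma$ it follows from Lemma 5.2. For $k=1$ and $t>\sigma$, the argument above uses (5.2) only for $u\le\max(\sigma,t-\sigma)$. It then gives $\|g'_t\|_t\le B+C\sigma$, with $C$ depending only on $B$ and $T$. When $C\sigma\le1$, induction on $\lceil t/\sigma\rceil$ proves (5.2). ∎

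*Proof of Proposition 5.1.* By (4.1) and Lemma 5.3, we have $\|e_s-e'_s\|\lesssim s\sigma$ for $\sigma\le s<\tau$. Since $m_\sigma=m'_\sigma$ and $m_\tau=0$, formula (4.3) gives
$$\|m'_\tau\|\lesssim\sigma\log(1/\sigma).$$
Also $\|D'_t\|_t\le K_0t^\kappa+Ct\sigma$ for $\sigma\le t\le\tau$. So the primed model is $(K_2,\tau)$-regular when $\varepsilon$ is small.

Lemma 4.3(2) now gives $\|c'-c_{(0,\delta)}\|\lesssim\sigma\log(1/\sigma)\lesssim\varepsilon^{\kappa/5}$. By (2.7) and (4.7),
$$[\mathsf W'_t-\mathsf W_t^{(0,\delta)}]_k\lesssim\varepsilon^{\kappa/5}.$$
Combining this with Lemma 5.3 finishes the proof. ∎

### 5.2 The spatial cutoff

**Proposition 5.4.** *For fixed $\varepsilon>0$, as $\delta,\delta'\downarrow0$,*
$$\sup_{t\le T}\big[\mathsf W_t^{(\varepsilon,\delta)}-\mathsf W_t^{(\varepsilon,\delta')}\big]_k\to0.$$

*Proof.* Let $\mathsf W'$ be the kernel of the mixed model $((\varepsilon,\delta'),c_{(\varepsilon,\delta)})$. Refine a given partition by adding the multiples of $\varepsilon$. Then $J^{(\varepsilon,\delta)}_t$ is a sum of boundedly many interactions between distinct pieces.

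By (4.8), Cauchy–Schwarz and Lemma 2.3,
$$\sup_{t\le T}\big[\mathsf W_t^{(\varepsilon,\delta)}-\mathsf W'_t\big]_k=o(1).$$
The two kernels coincide for $t\le\varepsilon$. Hence the mixed model is $(K_2,\tau)$-regular for small $\delta,\delta'$. Only the finitely many terms with $2s>\varepsilon$ change in (4.3), so $\|m'_\tau\|=o(1)$.

Lemma 4.3(2) gives $\|c_{(\varepsilon,\delta)}-c_{(\varepsilon,\delta')}\|=o(1)$. We conclude by (2.7) and (4.7). ∎

## 6 The polymer measure

*Proof of Theorem 1.2(1).* Given two small cutoffs $(\varepsilon,\delta)$ and $(\varepsilon',\delta')$, fix a small $\varepsilon_0>0$ and compare successively
$$(\varepsilon,\delta),\quad(0,\delta),\quad(\varepsilon_0,\delta),\quad(\varepsilon_0,\delta'),\quad(0,\delta'),\quad(\varepsilon',\delta').$$
Propositions 5.1 and 5.4 show that $\mathsf W^\rho_t$ is Cauchy for each $[\,\cdot\,]_k$ as $\rho\to(0,0)$. So all finite-dimensional densities converge uniformly in $\mathbf z$.

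Take $a=d_w+\frac12$. By (4.7) and Lemma 2.1,
$$W_t^\rho(x;\cdot)\big[d(X_r,X_s)^a\big]\lesssim|s-r|^{a/d_w}.$$
Since $a/d_w>1$, Kolmogorov's criterion gives tightness, and weak convergence follows.

To see that the limit is non-zero, choose $n$ with $u=t/n\le\tau$. Let $\Pi$ be the concatenation of $n$ copies of $W^\rho_u$, started at $x$. Its mass is at least $2^{-n}$ by the choice of $\tau$. The total interaction $I$ between the pieces satisfies $\Pi[I]\le C$ by Lemma 2.2. By Jensen's inequality, the mass of $W_t^\rho(x;\cdot)$ is
$$\Pi[e^{-\lambda I}]\ge2^{-n}\exp(-\lambda C2^n),$$
uniformly in $\rho$ and $x$. ∎

*Proof of Theorem 1.2(2).* By (2.5) and Lemma 2.2, the density $w$ differs from the product of the two-point functions by $O(t^\kappa Q)$. Each factor satisfies $\|g_u-p_u\|_u\le K_0t^\kappa$. Both bounds are uniform in $\rho$ and pass to the limit. ∎

*Proof of Theorem 1.2(3).* Write $\Pi^\rho=(W^\rho_s*W^\rho_t)(x;\cdot)$ and $\Pi=(W_s*W_t)(x;\cdot)$. The argument for part 1 shows that $\Pi^\rho\to\Pi$ weakly. We claim that

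$$\sup_{\delta}\ \Pi^{(0,\delta)}\big[(I^{\delta_1}-I^{\delta_2})^2\big]\to0\qquad\text{as }\delta_1,\delta_2\downarrow0.\tag{6.1}$$

By Lemma 2.2 and Proposition 5.1, replacing $(0,\delta)$ by $(\varepsilon_0,\delta)$ changes this second moment by $O(\varepsilon_0^{\kappa/5})$, uniformly in $\delta,\delta_1,\delta_2$. By (4.8), we have $\Pi^{(\varepsilon_0,\delta)}\le C_{\varepsilon_0}\mathbb P_x$. So Lemma 2.3 proves (6.1).

Each $I^{\delta_1}$ is a bounded continuous function of the path. Hence (6.1) shows that $I^\delta$ is Cauchy in $L^2(\Pi)$. Call its limit $I$.

For bounded continuous $F$, we have the exact identity
$$W^{(0,\delta)}_{s+t}(x;\cdot)[F]=\Pi^{(0,\delta)}\big[e^{-\lambda I^\delta}F\big].$$
By (6.1), we may replace $I^\delta$ on the right by $I^{\delta_1}$, with an error that vanishes as $\delta,\delta_1\downarrow0$. Letting first $\delta\downarrow0$ and then $\delta_1\downarrow0$ gives (1.3).

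Finally, let $s=t\le\tau$ and $\delta\le t$. In $\Pi[I^\delta]$, keep only the times $r$ and $t+u$ with $r,u\in[t/3,2t/3]$. By part 2, Lemma 2.1 and (2.1), each such pair contributes at least
$$\int p_r(x,z)\,p_{t-r+u+\delta}(z,z)\,dz-Ct^{\kappa-\nu}\gtrsim t^{-\nu}$$
when $t$ is small. Integrating over $r,u$ and letting $\delta\downarrow0$ gives $\Pi[I]\gtrsim t^{2-\nu}$. ∎

*Proof of Corollary 1.3.* The conditions in Proposition 4.4 are invariant under the group. By uniqueness, $c_\rho$ is invariant and hence constant. It therefore cancels when the measure is normalized. ∎

## 7 Appendix

### 7.1 Proof of Lemma 2.1

The bound $q_t\le t^{-\nu}$ is immediate, and $p_t\lesssim q_t$ follows from (HK) and compactness. The moment bound follows by summing over dyadic annuli, using $\mu(B(x,r))\lesssim r^{d_h}$.

For (2.3), a form of the classical 3P inequality, note that
$$q_t(x,y)\asymp\min\big\{\ell_t^{-d_h},\ \ell_t^\beta\,d(x,y)^{-d_h-\beta}\big\}.$$
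One of $s,t$ is at least $(s+t)/2$, and one of $d(x,z),d(z,y)$ is at least $d(x,y)/2$. Hence
$$\min\{q_s(x,z),q_t(z,y)\}\lesssim q_{s+t}(x,y).$$
Multiplying by the maximum of the two numbers gives (2.3).

For (2.4), let $i\ge0$ be the least integer with $d(x,y)\le2^i\ell_s$. By (2.1),
$$q_s(x,y)\lesssim2^{-i\beta}(2^i\ell_s)^{-d_h}\lesssim2^{-i\beta}\,p_{2^{id_w}s}(x,y).\qquad∎$$

### 7.2 Proof of Lemma 2.3

Expand the square as an integral over two marked times on each path, and fix $h>0$.

Consider first the configurations in which a marked time is within $h$ of an endpoint or of the other marked time on its path. Remove the two interactions as in the proof of Lemma 2.2. One of the four distances $r^*,s^*$ in (2.8) is then at most $h$. So these configurations contribute $O(h^\kappa)\,q_u(x,y)\,q_{u'}(x',y')$, uniformly in $\delta$ and $\delta'$.

In the other configurations, all time gaps lie in $[h,T]$. The densities are then products of heat kernels, and form a bounded equicontinuous family. The kernels $q_u$ and $q_{u'}$ are bounded below. On a bounded equicontinuous family, $P_\delta$ converges uniformly to the identity. Hence the integrands corresponding to $(I^\delta)^2$, $I^\delta I^{\delta'}$ and $(I^{\delta'})^2$ converge uniformly to the same limit, and their combination tends to zero.

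Letting $\delta,\delta'\downarrow0$ and then $h\downarrow0$ proves the lemma. ∎
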